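\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\def\mm{{\mathfrak m}}
\def\nn{{\mathfrak n}}
\def\MM{{\mathfrak M}}
\def\NN{{\mathfrak N}}
\def\bb{{\mathfrak b}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\rank{\operatorname{rank}}
\def\ch{\operatorname{ch}}
\def\ini{\operatorname{in}}
\def\chr{\operatorname{char}}

\begin{document}
\title{Dependence of Hilbert functions on the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Macaulay's theorem, Cohen--Macaulay standard graded algebras have the same Hilbert functions over every field. We show that this fails for local rings. In each dimension $d\ge 4$ there is a function which is the Hilbert function of a Cohen--Macaulay local algebra over a field of characteristic two, and of no such algebra in any other characteristic. For large $d$ there is even a sequence of Hilbert coefficients $e_0,\dots,e_d$ which occurs only in characteristic two.
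\end{abstract}

\maketitle

\section*{Introduction}

Let $(A,\mm)$ be a Noetherian local ring, $I$ an $\mm$-primary ideal and $M$ a finitely generated $A$-module of dimension $d$. The {\it $h$-polynomial} $h_{I,M}\in\ZZ[z]$ is defined by
$$\sum_{n\ge 0}\ell(M/I^{n+1}M)z^n=\frac{h_{I,M}(z)}{(1-z)^{d+1}} .$$
Together with $d$, it carries the same information as the Hilbert function. The Hilbert coefficients are the integers $e_i(I,M)=h_{I,M}^{(i)}(1)/i!$, $0\le i\le d$. We write $h_A$ for $h_{\mm,A}$.

Macaulay \cite{Mac} described the Hilbert functions of standard graded algebras by a system of inequalities. His theorem also determines the Hilbert functions of arbitrary local rings, and those of Cohen--Macaulay graded algebras (see \cite{St}). In each case the answer does not involve the ground field. Which functions occur for Cohen--Macaulay {\it local} rings? This basic problem is much harder, because the associated graded ring may have depth zero; see \cite{RV3}. Northcott \cite{No}, Narita \cite{Na}, and Kirby and Mehran \cite{KM} found inequalities among $e_0,e_1,e_2$. Elias \cite{El} characterized the Hilbert--Samuel polynomials in dimension one. Rossi and Valla \cite{RV1} and Wang \cite{Wa} settled Sally's conjecture on rings of almost minimal multiplicity.

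What can be said in general? Srinivas and Trivedi \cite{ST} proved that only finitely many Hilbert functions occur for Cohen--Macaulay rings of given dimension and multiplicity. This was extended by Rossi, Trung and Valla \cite{RTV}, and by Dung and Hoa \cite{DH}, who showed that for a module of depth $t$ the coefficients $e_0,\dots,e_{d-t}$ bound all the others. Thus there are many relations among the Hilbert coefficients. Like Macaulay's inequalities, the ones just mentioned are purely numerical, and one may hope to complete them to a Macaulay theorem for Cohen--Macaulay local rings.

The main result of this paper shows that no such theorem can be valid over all fields. {\it There is a polynomial $h$ such that, for every $d\ge4$ and every algebraically closed field $k$, a $d$-dimensional Cohen--Macaulay local $k$-algebra with $h$-polynomial $h$ exists if and only if $\chr k=2$} (Theorem \ref{main}). Moreover, the set of sequences $(e_0,\dots,e_d)$ which occur depends on the characteristic, even if all Cohen--Macaulay modules and all $\mm$-primary ideals are allowed (Theorem \ref{coeff}). It is easy to write down equations whose Hilbert function changes with the characteristic. The point here is that in the other characteristics no ring at all has the given function.

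The proof has two parts. In Section \ref{S1} we show that the Hilbert function of {\it every} graded reflexive module over a polynomial ring can be encoded in the Hilbert function of a Cohen--Macaulay local ring. Any other Cohen--Macaulay local algebra with the latter function gives back a reflexive module with the former one (Theorem \ref{transfer}). For this we use a variant of the Sally module of Vasconcelos \cite{V1}, for rings of large initial degree as in \cite{RV2}, together with the theorem of Ananyan and Hochster \cite{AH}. We apply the result to Tango's rank two vector bundle \cite{Ta}, which is defined in characteristic two. Barth and Elencwajg \cite{BE} proved that no stable bundle on the complex $\PP^4$ has its Chern classes. Since we only obtain a reflexive sheaf, we prove in Section \ref{S2} a version of their theorem for semistable reflexive sheaves, in every characteristic different from two. The main theorems are deduced in Section \ref{S3}.

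\section{Hilbert functions and reflexive modules}\label{S1}

Let $k$ be an algebraically closed field and $d\ge1$. Put $P=k[x_1,\dots,x_d]$ and $R=P[y]$, with the standard grading. For a finitely generated graded $R$-module $E$ let
$$\kappa_E(z)=(1-z)^{d+1}\sum_n(\dim_kE_n)z^n .$$
Then $\kappa_E(1)=\rank E$, and the determinant of $E$ is $R(-\kappa_E'(1))$. For $c,q\ge1$ we set
$$\sigma_{c,q}(z)=\sum_{j=0}^q\binom{c+j-1}{j}z^j .$$

We first pass from local rings to reflexive modules. Call a graded $P$-submodule $K\subseteq R^\rho$ {\it admissible} if
$$R^\rho/K\ \text{is torsion-free over }P,\qquad K\cap P^\rho=0,\qquad yK\subseteq K+P^\rho .$$
For $f\in K$ let $y*f$ be the unique element of $K$ congruent to $yf$ modulo $P^\rho$. This operator is $P$-linear of degree one. We always regard $K$ as a graded $R$-module by means of it.

\begin{Lemma}\label{adm}
An admissible module $K\subseteq R^\rho$ is finitely generated and reflexive over $R$. Every graded $R$-submodule $L\subseteq K$ satisfies $\rank L\le\rho$ and $\kappa_L'(1)\ge0$.
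\end{Lemma}

\begin{proof}
For $f=\sum_{i\le j}y^if_i$ with $f_i\in P^\rho$ and $f_j\ne0$, put $\ini(f)=y^jf_j$. If $f\in K$, then $\ini(y*f)=y\ini(f)$. Hence the initial terms of the elements of $L$ span an ordinary graded submodule $\ini(L)\subseteq R^\rho$ with the same Hilbert function as $L$. Homogeneous elements of $L$ whose initial terms generate $\ini(L)$ generate $L$. So $L$ is finitely generated, of rank $r\le\rho$. The determinant of $\ini(L)$ embeds in $\bigwedge^rR^\rho$, which gives $\kappa'_L(1)\ge0$.

Let $\pi$ be zero or a prime element of $P$. Since $R^\rho/K$ is torsion-free over $P$, the module $K/\pi K$ embeds in $(R/\pi R)^\rho$. Taking initial terms there, we see that $K/\pi K$ is torsion-free over $R/\pi R$. A prime $\mathfrak p\subset R$ of height at least two contains a prime element $\pi$ of $P$ and an element outside $\pi R$. Hence $K$ is torsion-free and $\operatorname{depth}K_{\mathfrak p}\ge2$ for all such $\mathfrak p$. So $K$ is reflexive.
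\end{proof}

We need the following case of the Eakin--Sathaye theorem \cite{ES}. If $G$ is a standard graded algebra over an infinite field and $\dim G_n\le n$ for some $n\geq 1$, then $G_n=yG_{n-1}$ for some $y\in G_1$.

\begin{Proposition}\label{nec}
Let $A$ be a Cohen--Macaulay local ring of dimension $d$ containing a field, and let $k$ be the algebraic closure of its residue field. Assume that
$$h_A=\sigma_{c,q}+z^q\theta,\qquad \theta\in z\ZZ[z],\qquad \rho:=\theta(1)\le q+1 .$$
Then $\theta=\kappa_K$ for some admissible $K\subseteq R^\rho$.
\end{Proposition}

\begin{proof}
We may assume that $A$ is complete with coefficient field $k$. Let $Q=(x_1,\dots,x_d)$ be a minimal reduction of $\mm$. Then $A$ is free of rank $h_A(1)=\sigma_{c,q}(1)+\rho$ over $S=k[[x_1,\dots,x_d]]$. Let $\nn$ be the maximal ideal of $S$.

Since $h_A\equiv(1-z)^{-c}$ modulo $z^{q+1}$, we have $\mm=(Q,w_1,\dots,w_c)$, and the monomials in $x,w$ of degree at most $q$ form a basis of $A/\mm^{q+1}$. Therefore $A$ has an $S$-basis consisting of the $w^\alpha$ with $|\alpha|\le q$ and of elements $u_1,\dots,u_\rho\in\mm^{q+1}$. With the convention $\nn^j=S$ for $j\le0$, put
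$$F_n=\bigoplus_{|\alpha|\le q}\nn^{n-|\alpha|}w^\alpha\ \oplus\ \bigoplus_{i=1}^\rho\nn^{n-q}u_i\ \subseteq\ \mm^n .$$
Comparing colengths, we get
\begin{equation}\label{EF}
\mm^q=F_q,\qquad \mm^{q+1}=F_{q+1}\oplus\bigoplus_i ku_i .
\end{equation}
In particular $F_{n+q}=Q^n\mm^q$ for $n\ge0$. Consider the graded $P$-module
$$T=\bigoplus_{n\ge0}\mm^{n+q+1}/F_{n+q+1}.$$
If $u\in A\setminus F_n$ and $0\neq f\in P_j$, then $fu\notin F_{n+j}$. So $T$ is torsion-free. Define a graded $P$-linear map $R^\rho\to T$ by sending $f\in R_n^\rho$ to the class of $\sum f_i(x,y)u_i$ in $T_n$, where $y\in\mm$ is chosen as follows.

By (\ref{EF}), $\ell(\mm^{q+1}/Q\mm^q)=\rho\le q+1$. Apply the Eakin--Sathaye theorem to the associated graded ring of $A$ modulo the initial forms of the $x_i$. With Nakayama's lemma it gives $y\in\mm$ such that $\mm^{q+1}=(Q,y)\mm^q$. Hence
$$T_n/P_1T_{n-1}=\mm^{n+q+1}/Q\mm^{n+q}$$
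is spanned over $k$ by the $y^nu_i$, and our map is surjective.

Let $K$ be its kernel. The definition of $F_n$ shows that $K\cap P^\rho=0$. By (\ref{EF}),
$$yF_{n+q+1}\subseteq Q^{n+1}\mm^{q+1}=F_{n+q+2}+\sum_iP_{n+1}u_i ,$$
so $yK\subseteq K+P^\rho$. Thus $K$ is admissible. Finally, $\ell(A/\mm^{n+1})=\ell(A/F_{n+1})-\dim_kT_{n-q}$, which gives
$$h_A=\sigma_{c,q}+\rho z^q-z^q(\rho-\kappa_K)=\sigma_{c,q}+z^q\kappa_K .\qedhere$$
\end{proof}

\begin{Example}
If $\rho=1$, then $K$ is free and $\theta$ is a power of $z$, in agreement with \cite{RV1,RV2}. For $\rho=2$ the module $K$ need not be free. Wang's two-dimensional ring with $h$-polynomial $1+3z+3z^3-z^4$ (see \cite{RV3}) has $\theta=3z^2-z^3$, the numerator belonging to a twist of the tangent bundle of $\PP^2$.
\end{Example}

Our next aim is to split off the low degree part of $\kappa_K$. Say that a graded module has {\it size at most $b$} if it has a graded presentation with at most $b$ generators and $b$ relations, all of degrees in $[-b,b]$.

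\begin{Lemma}\label{AH}
Let $L$ be a graded module of size at most $b$ over a polynomial ring over $k$. Then the ranks and shifts in its minimal free resolution, and the size of $L^{**}$, are bounded in terms of $b$ alone.
\end{Lemma}

\begin{proof}
By \cite[Corollary B]{AH}, the entries of a presentation matrix lie in a subalgebra generated by a regular sequence of forms, whose number and degrees are bounded independently of $k$ and of the number of variables. The polynomial ring is flat over this subalgebra. So the resolution and the double dual are extended from it, and there Hermann's degree bounds for syzygies \cite{He} apply.
\end{proof}

\begin{Lemma}\label{sep}
For $\theta\in\ZZ[z]$ and $\rho\ge1$ there is an integer $D=D(\theta,\rho)\geq 1$, independent of $d$ and $k$, with the following property. If $K\subseteq R^\rho$ is admissible and $\kappa_K\equiv\theta$ modulo $z^D$, then $K$ has a graded reflexive submodule $L$ with $\kappa_L=\theta$.
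\end{Lemma}

\begin{proof}
Starting with $L=0$, we enlarge a graded reflexive submodule $L\subseteq K$ step by step. Suppose that $L$ has size at most $b$ and that $\kappa_L\ne\theta$. By Lemma \ref{AH} there is an integer $m$, depending only on $b$ and $\theta$, which bounds $\deg\kappa_L$, $\deg\theta$ and $\kappa_L'(1)$. If $D>m$, then $\kappa_L\not\equiv\kappa_K$ modulo $z^{m+1}$. So there is a homogeneous $w\in K\setminus L$ of degree at most $m$.

As $L$ is reflexive and $K$ is torsion-free, the associated primes of $K/L$ have height at most one. Hence the ideal $L:w$ is zero or principal. If it is zero, put $L^+=L\oplus Rw$. If $L:w=(f)\neq 0$, then $L+Rw$ is presented with one more generator and one more relation than $L$, and by Lemma \ref{adm}
$$0\le\kappa'_{L+Rw}(1)=\kappa'_L(1)-\deg f .$$
So $1\le\deg f\le m$. In this case put $L^+=(L+Rw)^{**}\subseteq K$; it has the same determinant as $L+Rw$.

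In both cases $L^+$ is reflexive, and its size is bounded in terms of $b$ and $\theta$. The pair $(\rho-\rank L,\ \kappa_L'(1))$ of non-negative integers decreases lexicographically when $L$ is replaced by $L^+$. Thus the rank increases at most $\rho$ times, and the number of steps at a fixed rank is bounded in terms of the size of the first module of that rank. It follows that the number of steps, and all the integers $m$ which occur, are bounded in terms of $\theta$ and $\rho$. If $D$ exceeds this bound, the process can only stop with $\kappa_L=\theta$.
\end{proof}

We now go in the opposite direction. Let $\MM=(x_1,\dots,x_d,y)\subset R$. For an $R$-module $M$ which is finite and free over $P$, we denote by $h_M$ the $h$-polynomial of the function $\ell(M/\MM^{n+1}M)$.

\begin{Lemma}\label{module}
Let $E\ne0$ be a finitely generated graded reflexive $R$-module. After a linear change of coordinates, for every $N\gg0$ there is an $R$-module $M$ which is finite and free over $P$, is annihilated by a form monic in $y$, and has $h_M=\mu+z^N\kappa_E$ for some integer $\mu$.
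\end{Lemma}

\begin{proof}
Let $r=\rank E$. Choose coordinates such that the sheaf of $E$ is free at the point $(0:\dots:0:1)$. Then $E^*/(x)E^*$ is a $k[y]$-module of rank $r$. For $N\gg0$, choose $s_1,\dots,s_r\in E^*_N$ lifting a basis of its component of degree $N$. They form a basis of $E^*$ at that point, so they are linearly independent over $R$. Let $v_1,\dots,v_\mu$ be a $k$-basis of $E^*_{N-1}$; it generates $E^*_{\ge N-1}$. Regard $s$ and $v$ as maps $E\to R^r$ and $E\to R^\mu$. Expressing each $yv_j$ by the $x_iv_l$ and the $s_i$, we obtain
$$(y-\Lambda)v=\tau s ,$$
where $\Lambda$ is a $\mu\times\mu$ matrix over $P_1$ and $\tau$ is a $\mu\times r$ matrix over $k$. Put $U=R^\mu/(y-\Lambda)R^\mu$. As a graded $P$-module, $U\cong P^\mu$.

We claim that the kernel of the induced map $\bar\tau:R^r\to U$ is $s(E)\cong E(-N)$. It contains $s(E)$. Conversely, let $\tau f=(y-\Lambda)f'$ with $f\in R^r$ and $f'\in R^\mu$. Write $f=s(\xi)$ with $\xi\in E\otimes\operatorname{Frac}R$. Since $y-\Lambda$ is injective, $v(\xi)=f'$. So every element of $E^*_{\ge N-1}$ maps $\xi$ into $R$. As $\operatorname{depth}R\ge2$, so does every element of $E^*$. Hence $\xi\in E^{**}=E$.

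Let $M=P^r\oplus U$, with $y(f,u)=(0,\bar\tau f+yu)$. It is annihilated by $y\det(y-\Lambda)$. By induction on $n$,
$$\MM^{n+1}M=(x)^{n+1}P^r\oplus\big(U_{\ge n+1}+\bar\tau(R_n^r)\big).$$
By the claim, this has colength
$$(r+\mu)\binom{n+d}{d}-\dim_k\bar\tau(R_n^r)=\mu\binom{n+d}{d}+\dim_kE_{n-N}.\qedhere$$
\end{proof}

Next we need a ring over which $M$ is a module, and whose non-constant contribution to the $h$-polynomial lies in very high degrees.

\begin{Lemma}\label{ringB}
Let $g\in R$ be a form of degree $a\ge1$, monic in $y$, and let $D\ge1$. There is an $R$-algebra $B$ which is finite and free over $P$, maps onto $R/(g)$, and has
$$h_B=D+z^D+z^{D+1}+\dots+z^{D+a-1}.$$
\end{Lemma}

\begin{proof}
Let $\bar R=R/(gy^D)$. Inside $\bar R[x_1^{-1}]$ put
$$J=gP[y/x_1]=\bigoplus_{j<D}Pg(y/x_1)^j,\qquad B=\bar R+J=\bigoplus_{i<a}Py^i\oplus J .$$
Then $B$ is a graded ring, $J$ is an ideal, and $B/J=R/(g)$. Since $J\cong P(-a)^D$, we have $\MM^{n+1}B=\bar R_{\ge n+1}+J_{\ge n+1+a}$. Hence
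$$\ell(B/\MM^{n+1}B)=\sum_{j\le n}\dim_k\bar R_j+\sum_{j\le n+a}\dim_k(B/\bar R)_j .$$
The first sum contributes $1+z+\dots+z^{D+a-1}$ to $h_B$. As $B/\bar R=J/g\bar R$, the second contributes $D-(1+z+\dots+z^{D-1})$.
\end{proof}

The last construction turns the $\MM$-adic filtration of an algebra into the filtration by powers of a maximal ideal. It also makes the initial degree as large as Proposition \ref{nec} requires.

\begin{Lemma}\label{thick}
Let $C$ be a commutative $R$-algebra, finite and free over $P$, and let $q\ge1$. For some $c\geq 1$ there is a $d$-dimensional Cohen--Macaulay local $k$-algebra $A$ with residue field $k$ and
$$h_A=\sigma_{c,q}+z^q\big(h_C-h_C(0)\big).$$
\end{Lemma}

\begin{proof}
Let $\beta_1=1,\beta_2,\dots,\beta_c$ generate $C$ as an $R$-module. Put $O=P[w_1,\dots,w_c]$, $\bb=(w_1,\dots,w_c)$ and $\NN=(x)+\bb$. Let $O$ act on $C$ by $w_j\mapsto y\beta_j$. Then $\NN C=\MM C$, so $\NN^nC=\MM^nC$ for all $n$. The $P$-linear map
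$$\varphi:\bb^q\to C,\qquad w^\alpha\mapsto y^{|\alpha|-q}\beta^\alpha,$$
is $O$-linear and surjective.

The $P$-module $\bb^q/\bb^{q+1}$ is free of rank $\binom{c+q-1}{q}$. Put $\nu=\binom{c+q-1}{q}-h_C(0)$. We can choose $\psi:\bb^q\to(O/\bb)^\nu$ such that
$$(\varphi,\psi):\bb^q\to C\oplus(O/\bb)^\nu$$
becomes bijective after tensoring with $O/\NN$. By Nakayama's lemma it is surjective at $\NN$. Let $\mathfrak a$ be its kernel, and put $A=(O/\mathfrak a)_\NN$. There is an exact sequence
$$0\to(C\oplus(O/\bb)^\nu)_\NN\to A\to(O/\bb^q)_\NN\to0 .$$
The outer terms are localizations of finite free $P$-modules. So $x_1,\dots,x_d$ is a regular sequence and a system of parameters of $A$.

For $n\ge q$ we have $(\NN^n+\mathfrak a)\cap\bb^q=\NN^{n-q}\bb^q+\mathfrak a$. Thus the filtration induced on the left term is its $\NN$-adic filtration shifted by $q$. Therefore
$$h_A=\sum_{j<q}\binom{c+j-1}{j}z^j+z^q(h_C+\nu).\qedhere$$
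\end{proof}

We can now put the two directions together.

\begin{Theorem}\label{transfer}
Let $E\neq 0$ be a finitely generated graded reflexive module over a polynomial ring in $d_0+1\ge2$ variables over an algebraically closed field $k_0$. There is a polynomial $h\in\ZZ[z]$ with the following properties.

{\rm (i)} For every $d\ge d_0$ and every field $k\supseteq k_0$, there is a $d$-dimensional Cohen--Macaulay local $k$-algebra with residue field $k$ and $h$-polynomial $h$.

{\rm (ii)} Let $A$ be any Cohen--Macaulay local ring of dimension $d\geq 1$ containing a field, with $h_A=h$. Let $k$ be the algebraic closure of its residue field. Then there is a graded reflexive module $E'$ over $k[x_1,\dots,x_d,y]$ with $\kappa_{E'}=\kappa_E$.
\end{Theorem}

\begin{proof}
Apply Lemma \ref{module} with $N$ so large that $\theta:=z^N\kappa_E\in z\ZZ[z]$. Let $g$ be a form of degree $a\geq 1$, monic in $y$, which annihilates the resulting module $M$. Put
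$$\rho=q=\rank E+a,\qquad D=D(\theta,\rho).$$
Note that $\rho$ is fixed before $D$ is chosen. Let $B$ be as in Lemma \ref{ringB}. Then $M$ is a $B$-module, and the idealization $C=B\ltimes M$ has $h_C=h_B+h_M$. Lemma \ref{thick} gives a Cohen--Macaulay local $k_0$-algebra of dimension $d_0$ with $h$-polynomial
\begin{equation}\label{Eh}
h=\sigma_{c,q}+z^q\big(z^N\kappa_E+z^D+\dots+z^{D+a-1}\big).
\end{equation}
Extending the field and adjoining variables, we obtain (i).

Let $A$ be as in (ii). The polynomial in parentheses in (\ref{Eh}) has value $\rho=q$ at $z=1$. By Proposition \ref{nec}, it equals $\kappa_K$ for an admissible $K\subseteq R^\rho$. By Lemma \ref{sep}, $K$ contains a graded reflexive module $L$ with $\kappa_L=z^N\kappa_E$. Take $E'=L(N)$.
\end{proof}

\section{Reflexive sheaves of rank two on $\PP^4$}\label{S2}

In this section the ground field $k$ is algebraically closed, and $H$ denotes the hyperplane class. A reflexive sheaf $\cE$ of rank two on $\PP^n$ with $c_1=0$ satisfies $\cE^*\cong\cE$. It is {\it semistable} if $H^0(\cE(-1))=0$, and {\it stable} if $H^0(\cE)=0$. We use the following facts, which hold in every characteristic.

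\begin{itemize}
\item[(a)] If $n\ge3$, the restriction of $\cE$ to a general hyperplane is reflexive \cite[Corollary 1.1.14]{HL}. It is semistable if $\cE$ is \cite[Theorem 3.1]{Mar}.
\item[(b)] If $n=3$ and $c_3(\cE)=0$, then $\cE$ is locally free \cite[Proposition 2.6]{Ha}.
\item[(c)] A stable bundle $\cG$ of rank two on $\PP^3$ with $c_1=0$ has a {\it spectrum} \cite[Section 7]{Ha}. This is a list of $c_2(\cG)$ integers $k_i$, symmetric about zero and without gaps, such that $h^1(\cG(j))=\sum_ih^0(\cO_{\PP^1}(k_i+j+1))$ for $j\le-1$.
\end{itemize}

\begin{Lemma}\label{P3}
Let $\cG$ be a semistable bundle of rank two on $\PP^n$ with $c_1=0$ and $c_2=3$.

{\rm (i)} If $n=3$, then $h^1(\cG(-2))\le1$ and $h^1(\cG(j))=0$ for $j\le-3$.

{\rm (ii)} If $n=4$, then $H^0(\cG)=0$.
\end{Lemma}

\begin{proof}
If $n=3$ and $\cG$ is stable, its spectrum is $(0,0,0)$ or $(-1,0,1)$, and (i) follows. So let $n\in\{3,4\}$, and suppose that $\cG$ has a non-zero section. We get an exact sequence
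$$0\to\cO\to\cG\to\mathcal I_Z\to0,$$
where $Z$ is a local complete intersection of codimension two and degree three, with $\omega_Z=\cO_Z(-n-1)$.

Let $n=3$. If $Z$ were generically reduced along an integral component $Y$, then $\omega_Y$ would embed in $\cO_Y(-4)$. This would give $2p_a(Y)-2\le-4\deg Y$, which is impossible. So $Z$ is a triple line. For $n=4$, a general hyperplane section shows that $Z$ is a triple plane.

In both cases a linear projection $Z\to\Pi:=Z_{\rm red}$ is finite and flat. Its fibres are local Gorenstein of length three, hence isomorphic to $\operatorname{Spec}k[\epsilon]/(\epsilon^3)$. Therefore $\mathcal L=\mathcal I_\Pi/(\mathcal I_\Pi^2+\mathcal I_Z)$ is a line bundle on $\Pi$, and $\cO_Z$ has a filtration with quotients $\cO_\Pi,\mathcal L,\mathcal L^2$.

If $n=3$, then $\omega_Z=\cO_Z(-4)$ gives $\chi(\cO_Z)=6$, so $\mathcal L=\cO_\Pi(1)$. Since $h^1(\cG(j))=h^0(\cO_Z(j))$ for $j<0$, we get (i). If $n=4$, restriction to a general hyperplane again gives $\mathcal L=\cO_\Pi(1)$. But $\mathcal L$ is a quotient of the conormal bundle $\cO_\Pi(-1)^2$, while two quadratic forms on a plane have a common zero. This proves (ii).
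\end{proof}

If $\cE$ has rank two and total Chern class $1+3H^2$ on $\PP^4$, then $\ch\cE=2-3H^2+\frac34H^4$, and Riemann--Roch gives
\begin{equation}\label{RR}
\chi(\cE(-2))=1,\qquad\chi(\cE(-1))=-2 .
\end{equation}

\begin{Lemma}\label{free}
Assume that $\chr k\ne2$. A semistable reflexive sheaf $\cE$ of rank two on $\PP^4$ with total Chern class $1+3H^2$ is locally free.
\end{Lemma}

\begin{proof}
By (a) and (b), the restriction $\cG$ of $\cE$ to a general hyperplane is a bundle as in Lemma \ref{P3}(i). Hence $\cE$ is locally free outside a finite set $\Sigma$. Take a locally free resolution $0\to\mathcal F_2\to\mathcal F_1\to\mathcal F_0\to\cE\to0$. Its dual has cohomology sheaves $\cE^*\cong\cE$ and $\mathcal L_i=\mathcal Ext^i(\cE,\cO)$, $i=1,2$. Since $\ch\cE$ has only terms of even degree, the dual complex also has Chern character $\ch\cE$. So $\mathcal L_1$ and $\mathcal L_2$ have the same length $l$. We have to show that $l=0$.

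Choose a bundle $\mathcal C$ mapping onto $\ker(\mathcal F_1^*\to\mathcal F_2^*)$, and put $\mathcal N=\ker(\mathcal F_0^*\oplus\mathcal C\to\mathcal F_1^*)$. The projection $\mathcal N\to\mathcal C$ has kernel $\cE$ and cokernel $\mathcal L_1$. As $\mathcal N$ is a third syzygy, it has a locally free resolution $0\to\mathcal A\to\mathcal B\to\mathcal N\to0$. We obtain a complex of bundles
$$\cM:\quad\mathcal A\to\mathcal B\to\mathcal C$$
in degrees $-1,0,1$, with cohomology sheaves $0,\cE,\mathcal L_1$. Its restriction to a general hyperplane is quasi-isomorphic to $\cG$.

First we bound $l$. Write $h^i(\cM(j))$ for the dimension of hypercohomology; it vanishes unless $0\le i\le4$. We have $h^1(\cM(j))=0$ for $j\ll0$ and $h^3(\cM(j))=0$ for $j\gg0$. The restriction sequences, Lemma \ref{P3}(i) and Serre duality give
\begin{align*}
h^1(\cM(-2))&\le\sum_{j\le-2}h^1(\cG(j))\le1,\\
h^3(\cM(-2))&\le\sum_{j\ge-1}h^2(\cG(j))=\sum_{j\le-3}h^1(\cG(j))=0 .
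\end{align*}
By (\ref{RR}), $1-l=\chi(\cM(-2))\ge-1$. Thus $l\le2$.

Now let $\mathcal W$ be the antisymmetric summand of $\cM\otimes\cM$:
$$S^2\mathcal A\to\mathcal A\otimes\mathcal B\to{\textstyle\bigwedge^2}\mathcal B\oplus(\mathcal A\otimes\mathcal C)\to\mathcal B\otimes\mathcal C\to S^2\mathcal C ,$$
in degrees $-2,\dots,2$. Outside $\Sigma$ it is quasi-isomorphic to $\bigwedge^2\cE=\cO$. Its terms have depth four along $\Sigma$, so $\mathcal H^i_\Sigma(\mathcal W)=0$ for $i<2$. Let $\iota$ be the inclusion of $\PP^4\setminus\Sigma$. Then $\mathcal H^i(\mathcal W)\to R^i\iota_*\cO$ is bijective for $i\le0$ and injective for $i=1$. Since $\iota_*\cO=\cO$ and $R^1\iota_*\cO=0$, the only cohomology sheaves of $\mathcal W$ are $\mathcal H^0=\cO$ and $\mathcal H^2=S^2\mathcal L_1$.

On the other hand, $\ch\cM=2-3H^2+(\frac34-l)H^4$, and $2\ch\mathcal W=(\ch\cM)^2-\sum_i2^i\ch_i\cM$. Comparing coefficients of $H^4$, we get
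$$\ell(S^2\mathcal L_1)=\tfrac12\big(9-12(\tfrac34-l)\big)=6l .$$
But $\ell(S^2\mathcal L_1)\le l^2$ and $l\le2$. Hence $l=0$.
\end{proof}

For stable bundles over the complex numbers, the non-existence part of the next theorem is due to Barth and Elencwajg \cite{BE}. The skew form in the proof is the one behind the mod $2$ invariant of Atiyah and Rees \cite{AR}.

\begin{Theorem}\label{sheaf}
A semistable reflexive sheaf of rank two on $\PP^4_k$ with total Chern class $1+3H^2$ exists if and only if $\chr k=2$.
\end{Theorem}

\begin{proof}
In characteristic two, a twist of Tango's bundle is a stable bundle of rank two on $\PP^5$ with $c_1=0$ and $c_2=3$; see \cite{Ta}, and \cite{DMS,Fa} for its cohomology. By (a), its restriction to a general hyperplane is as required.

Let $\chr k\ne2$, and suppose that $\cE$ is such a sheaf. By Lemmas \ref{free} and \ref{P3}(ii), it is a bundle with $H^0(\cE)=0$. Write $H^i(j)=H^i(\cE(j))$, and let $h^i(j)$ be its dimension. By Serre duality, $h^i(j)=h^{4-i}(-5-j)$. Let $V$ be the space of linear forms, let $x\in V$ be general, and let $\cG$ be the restriction of $\cE$ to $x=0$.

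Lemma \ref{P3}(i) and the restriction sequences give $h^1(j)=0$ for $j\le-3$, and an exact sequence
$$0\to H^1(-2)\to H^1(\cG(-2))\to H^2(-3)\xrightarrow{x}H^2(-2).$$
So $\varepsilon:=h^1(-2)\le1$, and $x$ is injective on $H^2(-3)$ if $\varepsilon=1$. From (\ref{RR}) and duality we get
\begin{equation}\label{dims}
h^2(-3)=1+\varepsilon,\qquad h^1(-1)=2+h^2(-4).
\end{equation}

For $v\in V$, multiplication $v:H^2(-3)\to H^2(-2)=H^2(-3)^*$ is given by the bilinear form
$$(\eta,\eta')\mapsto v\,\eta\wedge\eta'\in H^4\big(({\textstyle\bigwedge^2}\cE)(-5)\big)=k .$$
This form is skew-symmetric, because $\eta$ and $\eta'$ have even cohomological degree. As $\chr k\ne2$, the space of skew forms on $H^2(-3)$ has dimension $\varepsilon$. Therefore
\begin{equation}\label{kill}
H^2(-3)\ \text{is annihilated by a subspace of $V$ of dimension }5-\varepsilon .
\end{equation}

{\it Claim}: Let $j\le-3$, and let $U\subseteq V$ have dimension at least three. There is an injective linear map
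$$\omega_U:\{\eta\in H^2(j)\mid U\eta=0\}\longrightarrow{\textstyle\bigwedge^2}U^*\otimes H^1(j+2),$$
compatible with restriction to subspaces of dimension at least three. In particular, if $\eta\ne0$, then $\omega_U(\eta)$ vanishes on no three-dimensional subspace of $U$.

Indeed, the Koszul complex
$$0\to\cE(j)\to U^*\otimes\cE(j+1)\to{\textstyle\bigwedge^2}U^*\otimes\cE(j+2)\to{\textstyle\bigwedge^3}U^*\otimes\cE(j+3)$$
is exact and functorial in $U$. Let $\mathcal Q$ be the cokernel of $\cE(j)\to U^*\otimes\cE(j+1)$. Since $H^1(j+1)=0$, the source of $\omega_U$ is $H^1(\mathcal Q)$. Since $H^0(j+3)=0$, this injects into $\bigwedge^2U^*\otimes H^1(j+2)$. The claim follows.

\smallskip\noindent{\bf Case 1}: $\varepsilon=0$. As $h^2(-3)=1$, every $\eta\in H^2(-4)$ is annihilated by a four-dimensional subspace of $V$. Since $H^1(-2)=0$, the claim gives $\eta=0$. So $h^1(-1)=2$ by (\ref{dims}). By (\ref{kill}) we may apply the claim to $U=V$ and a generator of $H^2(-3)$. We obtain two alternating forms $\omega_1,\omega_2$ on $V$ with no common isotropic subspace of dimension three.

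But such a subspace exists. As $\dim V=5$, there is $v\ne0$ in the radical of $\omega_1$. Choose a four-dimensional subspace $V'\ni v$ with $\omega_2(v,V')=0$. Both forms descend to the three-dimensional space $V'/kv$. They vanish on a common non-zero element of $\bigwedge^2(V'/kv)$, and every such element is decomposable. The preimage in $V'$ of the corresponding plane is isotropic for both forms, a contradiction.

\smallskip\noindent{\bf Case 2}: $\varepsilon=1$. For linearly independent $v,v'\in V$, the sequence $0\to\cE(-2)\to\cE(-1)^2\to\cE$ is exact. Since $H^0(\cE)=0$, the map $(v,v'):H^1(-2)\to H^1(-1)^2$ is injective. So the annihilator of $H^1(-2)$ in $V$ has dimension at most one, and $h^1(-1)\ge4$. By (\ref{dims}), $h^2(-4)\ge2$.

By (\ref{kill}), some four-dimensional $U\subset V$ annihilates $H^2(-3)$. It also annihilates $H^2(-4)$, because $x(v\eta)=v(x\eta)=0$ for $v\in U$ and $\eta\in H^2(-4)$, and $x$ is injective on $H^2(-3)$. The claim embeds $H^2(-4)$ in $\bigwedge^2U^*$. As $h^2(-4)\ge2$, the Pfaffian of $\omega_U(\eta)$ vanishes for some $\eta\ne0$. Then $\omega_U(\eta)$ has rank at most two, so it vanishes on a three-dimensional subspace. This again contradicts the claim.
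\end{proof}

\section{Hilbert functions and coefficients in characteristic two}\label{S3}

We are ready to prove the main result.

\begin{Theorem}\label{main}
There is a polynomial $h\in\ZZ[z]$ such that the following hold for every $d\ge4$.

{\rm (i)} Over every algebraically closed field $k$ of characteristic two, there is a $d$-dimensional Cohen--Macaulay local $k$-algebra $A$ with residue field $k$ and $h_A=h$.

{\rm (ii)} If $A$ is a $d$-dimensional Cohen--Macaulay local ring containing a field and $h_A=h$, then $A$ has characteristic two.
\end{Theorem}

\begin{proof}
Let $\cE_0$ be a sheaf as in Theorem \ref{sheaf} over $\overline{\mathbb F}_2$. Then $E=\bigoplus_nH^0(\cE_0(n))$ is a graded reflexive module over a polynomial ring in five variables. It vanishes in negative degrees, so $\kappa_E\in\ZZ[z]$. Let $h$ be the polynomial attached to $E$ by Theorem \ref{transfer}. Then (i) holds.

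Let $A$ be as in (ii), and let $k$ be the algebraic closure of its residue field. Theorem \ref{transfer}(ii) gives a graded reflexive module $E'$ over $k[x_1,\dots,x_d,y]$ with $\kappa_{E'}=\kappa_E$. Let $\cE$ be its sheaf on $\PP^d_k$. Then $\ch\cE=\kappa_E(e^{-H})$, which agrees with $\ch\cE_0$ modulo $H^5$. So $\cE$ has rank two, and its total Chern class is $1+3H^2$ modulo $H^5$. Since $E'$ has depth at least two, $H^0(\cE(-1))=E'_{-1}=0$. Thus $\cE$ is semistable. By (a), its restriction to a general $\PP^4$ is reflexive and semistable. Theorem \ref{sheaf} shows that $\chr k=2$.
\end{proof}

The Hilbert coefficients determine the $h$-polynomial only modulo $(z-1)^{d+1}$. To pass to them we use another consequence of Lemma \ref{AH}. The Cayley--Hamilton argument in its proof goes back to Vasconcelos \cite{V2}.

\begin{Lemma}\label{deg}
For every $e\geq 1$ there is an integer $\delta(e)$ with the following property. Let $(A,\mm)$ contain a field, let $I$ be $\mm$-primary, and let $M$ be a Cohen--Macaulay module of dimension $d\geq 1$ with $e_0(I,M)=e$. Then $\deg h_{I,M}\le\delta(e)$.
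\end{Lemma}

\begin{proof}
We may assume that $A$ is complete with algebraically closed coefficient field $k$, and that $M$ is faithful. Let $Q=(x_1,\dots,x_d)$ be a minimal reduction of $I$. Then $M$ is free of rank $e$ over $S=k[[x_1,\dots,x_d]]$, whose maximal ideal we call $\nn$. Since $\ell(IM/QM)\le e$, we may assume without changing the modules $I^nM$ that $I=(Q,y_1,\dots,y_e)$.

The Rees algebra $A[It]$ is finite over the normal ring $S[\nn t]$. Hence $\lambda t$ is integral over $S[\nn t]$ for every eigenvalue $\lambda$ of $y_j$ on $M$. So the $i$-th elementary symmetric function of these eigenvalues lies in $\nn^i$. By the Cayley--Hamilton theorem, $y_j^eM\subseteq QI^{e-1}M$. Thus $I^nM=QI^{n-1}M$ for $n\ge r:=e^2$. With $\nn^j=S$ for $j\le 0$, we get an inclusion of graded $P$-modules
$$T:=\bigoplus_{n\geq 0}I^nM/\nn^nM\ \subseteq\ \bigoplus_{n\geq 0}\nn^{n-r}M/\nn^nM\ \cong\ \bigoplus_{j=1}^rP(-j)^e .$$
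The module $T$ is generated in degrees less than $r$. Its number of generators of degree $n$ is $\ell(I^nM/QI^{n-1}M)\le e^{n+1}$. By Lemma \ref{AH}, applied to the cokernel of this inclusion, the Hilbert series of $T$ is $p(z)/(1-z)^d$ with $\deg p$ bounded in terms of $e$. Finally, $z\,h_{I,M}(z)=ez-(1-z)p(z)$.
\end{proof}

\begin{Theorem}\label{coeff}
For every sufficiently large $d$ there are integers $e_0,\dots,e_d$ with the following properties.

{\rm (i)} They are the Hilbert coefficients of the maximal ideal of a $d$-dimensional Cohen--Macaulay local ring of characteristic two.

{\rm (ii)} Let $(A,\mm)$ contain a field of characteristic different from two. Then there is no pair consisting of an $\mm$-primary ideal $I$ and a $d$-dimensional Cohen--Macaulay $A$-module $M$ such that $e_i(I,M)=e_i$ for all $0\le i\le d$.
\end{Theorem}

\begin{proof}
Let $h$ be as in Theorem \ref{main}, let $d\ge\max\{4,\ \deg h,\ \delta(h(1))\}$, and put $e_i=h^{(i)}(1)/i!$. Then (i) holds.

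Suppose that $(I,M)$ is a pair as in (ii). By Lemma \ref{deg}, both $h_{I,M}$ and $h$ have degree at most $d$. They agree modulo $(z-1)^{d+1}$, so they are equal. In particular $\ell(M/IM)=h(0)=1$. Hence $M$ is isomorphic to a quotient ring $A'$ of $A$, and $IA'$ is its maximal ideal. So $A'$ is Cohen--Macaulay with $h_{A'}=h$, contrary to Theorem \ref{main}(ii).
\end{proof}

\begin{Remark}
(i) The polynomial $h$ has the form (\ref{Eh}). Its degree and multiplicity depend on the bounds in \cite{AH}, and we have not tried to make them explicit.

(ii) We do not know whether the set of Hilbert functions depends on the characteristic in dimensions $1\le d\le3$, or whether some odd characteristic differs from characteristic zero. By Theorem \ref{transfer}, for the second question it would suffice to find a Hilbert function of reflexive modules which occurs in only one of the two characteristics. Rings without a field are not treated here.
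\end{Remark}

\end{document}
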